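\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{maintheo}{Main Theorem}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem*{conjA}{Conjecture A}
\newtheorem{lemma}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Fact}{Fact}
\renewcommand{\proofname}{\normalfont\textsc{Proof}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\SAut}{\mathrm{SAut}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}

\title{\textbf{Representations of small degree\\ of the automorphism group of a free group}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
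\maketitle
\tableofcontents

\section{Introduction}

\subsection*{The Problem and the Main Results}

Let $F_n$ be the free group on $x_1,\dots,x_n$. Let $\Gamma=\SAut(F_n)$ be the group of automorphisms that act on the abelianization $\Z^n$ with determinant $1$. It maps onto $\SL_n(\Z)$, with kernel $\IA_n$. We call a representation of $\Gamma$ \emph{algebraic} if it is pulled back from an algebraic representation of $\SL_n(\C)$. All representations are complex and finite dimensional.

We ask how large an irreducible representation of $\Gamma$ must be if it does not come from $\SL_n(\Z)$. The known examples have degree exponential in $n$. To our knowledge, the earlier lower bounds are linear in $n$ for $\Aut(F_n)$ and quadratic for $\Out(F_n)$. We determine the answer up to a bounded factor.

\begin{maintheo}
Let $n\geq5$ and let $V$ be a representation of $\SAut(F_n)$ of degree less than $2^{n-2}-1$. Then $\IA_n$ acts unipotently on $V$, and every composition factor of $V$ is algebraic.

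In particular, every irreducible representation of $\Aut(F_n)$ or of $\Out(F_n)$ of degree less than $2^{n-2}-1$ factors through $\GL_n(\Z)$.
\end{maintheo}

For unitary representations, which include those with finite image, we obtain the exact bound.

\begin{theoA}
Let $n\geq5$. Every unitary representation of $\SAut(F_n)$ of degree at most $2^n-2$ factors through $\SL_n(\F_2)$. The least degree of a nontrivial unitary representation of $\SAut(F_n)$ is $2^n-2$.
\end{theoA}

This settles the problem of finding the smallest set on which $\SAut(F_n)$ acts nontrivially.

\begin{theoB}
Let $n\geq5$. Every proper subgroup of $\SAut(F_n)$ has index at least $2^n-1$. The subgroups of index $2^n-1$ are the stabilizers of the nonzero vectors and of the hyperplanes of $\F_2^n$.
\end{theoB}

Both theorems fail for $n=4$, because $\SL_4(\F_2)\simeq A_8$. Next, a standard construction shows that the bound in the Main Theorem has the right order.

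\begin{theoC}
Let $n\geq5$. The least degree of an irreducible representation of $\SAut(F_n)$ that does not factor through $\SL_n(\Z)$ lies between $2^{n-2}-1$ and $2^n-1$. Among unitary representations it equals $2^n-1$.
\end{theoC}

A factor of about four remains in the non-unitary case. We do not prove the following statement, which would remove it.

\begin{conjA}
The Main Theorem holds for all degrees less than $2^n-2$.
\end{conjA}

\subsection*{The Approach}

The plan resembles that of Levaillant's study of the Lawrence--Krammer representation \cite{Lev}. She shows that a proper submodule is annihilated by a family $X_{ij}$ of conjugates of one element, so that it is a module over the Hecke algebra. She then restricts to fewer strands and uses the gaps between the small degrees of Hecke modules. Each restriction imposes a condition on the parameters, and these conditions can hold together only in the listed cases. We borrow the viewpoint of annihilation by conjugates and restriction to fewer generators, but none of the computations with the BMW algebra.

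Here $\SL_n(\Z)$ replaces the Hecke algebra, and we must show that an irreducible module $V$ of small degree is annihilated by the conjugates of one operator $Y$, the logarithm of a partial conjugation. We restrict $V$ to the $\binom n2$ subgroups that involve only $n-2$ generators. A gap in the degrees of the representations of $\SL_{n-2}$ gives one grading of $V$ for each restriction. If a monomial containing $Y$ has nonzero trace, then each grading imposes a linear inequality on it. The sum of these inequalities is false, and $Y=0$ follows.

Two further ideas are taken from elsewhere. Formanek and Procesi \cite{FP} exploit a subgroup that is conjugate to the diagonal in a product of two commuting copies of it. Section 3 is a quantitative version of this, with $2n-4$ copies. The use of signed permutations to multiply composition factors is common in the subject; see \cite{PR,Kie,BKP}.

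\subsection*{Some History and Recent Developments}

Formanek and Procesi \cite{FP} proved that $\Aut(F_n)$ is not linear for $n\geq3$. Potapchik and Rapinchuk \cite{PR} classified its representations of degree at most $2n-2$. Kielak \cite{Kie} proved that for $n\geq6$ every representation of $\Out(F_n)$ of degree less than $\binom{n+1}2$ factors through $\GL_n(\Z)$. These are the closest earlier results to the Main Theorem.

Reducible representations of polynomial degree need not factor through $\GL_n(\Z)$, as examples in \cite{PR} and in Turchin and Willwacher \cite{TW} show. So ``unipotently'' cannot be replaced by ``trivially''. Grunewald and Lubotzky \cite{GL} built many representations of finite index subgroups from the homology of finite covers. After induction to $\Aut(F_n)$, those coming from nontrivial covers have at least exponential degree.

Baumeister, Kielak and Pierro \cite{BKP} showed that $\SL_n(\F_2)$ is the smallest non-abelian quotient of $\Aut(F_n)$. On the way, they bounded the index of a proper subgroup of $\SAut(F_n)$ from below by an exponential function with base smaller than $2$. Spector \cite{Spe} improved the bound by computer for small $n$. These are the closest earlier results to Theorem B.

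For related work on braid groups and mapping class groups, see Sysoeva \cite{Sys}, Brevidelli \cite{Bre}, and Kaufmann, Salter, Zhang and Zhong \cite{KSZZ}. The last paper raises the mapping class group analogue of our question.

\section{Background and Notations}

Throughout, $n\geq5$ and $[n]=\{1,\dots,n\}$. A \emph{letter} is an element $a=x_i^{\pm1}$, and $|a|=i$ is its index. For $I\subseteq[n]$, a \emph{letter of $I$} is a letter with index in $I$. We write $F_I$ for the group generated by these letters, and $H_I=F_I^{\mathrm{ab}}\otimes\C$. We regard $\Gamma_I=\SAut(F_I)$ and its subgroup $\IA_I$ as subgroups of $\Gamma$ that fix the other generators. Automorphisms are composed from right to left.

Let $a$ be a letter and let $w$ be a word that does not involve the index $|a|$. We define $T_a(w)\in\Gamma$ by
$$a\longmapsto aw,\qquad x_j\longmapsto x_j\quad(j\neq|a|),$$
and we put $K_a(w)=T_a(w)T_{a^{-1}}(w)$. Thus $K_a(w)$ sends $a$ to $w^{-1}aw$. When $b$ is a letter, $T_a(b)$ is a \emph{transvection}. A signed permutation $\pi$ of the generators conjugates $T_a(w)$ to $T_{\pi(a)}(\pi(w))$. Hence all transvections are conjugate in $\Gamma$.

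\begin{lemma}\label{rel}
(i) The map $w\mapsto T_a(w)$ is a homomorphism. If $\varphi$ fixes $a$ and preserves $F_{[n]\setminus\{|a|\}}$, then $\varphi T_a(w)\varphi^{-1}=T_a(\varphi(w))$. If $a\neq a'$ and $w,w'$ involve neither $|a|$ nor $|a'|$, then $T_a(w)$ and $T_{a'}(w')$ commute.

(ii) Let $\varphi=T_b(c)$ be a transvection, and let $w$ involve neither $|b|$ nor $|c|$. Then
\begin{align}
\varphi\,T_b(w)\,\varphi^{-1}&=T_b(cwc^{-1}),\label{r1}\\
\varphi\,T_{c^{-1}}(w)\,\varphi^{-1}&=T_{c^{-1}}(w)\,T_b(w),\label{r2}\\
\varphi\,T_c(w)\,\varphi^{-1}&=T_c(w)\,T_b(cwc^{-1})^{-1}.\label{r3}
\end{align}
In (\ref{r2}) and (\ref{r3}) the two factors on the right commute. If $a\notin\{b,c,c^{-1}\}$ and $w$ does not involve $|a|$, then $\varphi$ commutes with $T_a(w)$.
\end{lemma}

\begin{proof}
Part (i) is checked on the generators. It gives (\ref{r1}) and the last assertion. Both sides of (\ref{r2}) send $b$ to $bw$ and $c^{-1}$ to $c^{-1}w$. Both sides of (\ref{r3}) send $b$ to $bcw^{-1}c^{-1}$ and $c$ to $cw$. The other generators are fixed. The factors commute by (i); for (\ref{r3}), note that $T_c(w)$ fixes the word $cwc^{-1}$.
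\end{proof}

We quote four results.

\begin{Fact}[Nielsen, Magnus; see \cite{Mag,Ger,Kaw}]\label{magnus}
Let $m=|I|\geq3$. The group $\Gamma_I$ is generated by its transvections and maps onto $\SL_m(\Z)$. The kernel $\IA_I$ is the normal closure in $\Gamma_I$ of $K_a(b)$, for any letters $a,b$ of $I$ with distinct indices. As a $\Gamma_I$-module, $\IA_I^{\mathrm{ab}}\otimes\C\simeq H_I^*\otimes\Lambda^2H_I$.
\end{Fact}

\begin{Fact}[Formanek--Procesi \cite{FP}]\label{fp}
Let $G$ be a group and $\rho$ a representation of $G\times G$. Suppose that an invertible operator $\tau$ satisfies $\tau\rho(g,g)\tau^{-1}=\rho(1,g)$ for all $g\in G$. Then $\rho(G\times1)$ is nilpotent-by-abelian-by-finite. In particular it is virtually solvable.
\end{Fact}

\begin{Fact}[Bass--Milnor--Serre \cite{BMS}; see also {\cite[Corollary 2.3]{Har}}]\label{bms}
Let $m\geq3$. A representation of $\SL_m(\Z)$ in which the elementary matrices act unipotently extends to an algebraic representation of $\SL_m(\C)$. The squares of the elementary matrices normally generate the kernel of $\SL_m(\Z)\to\SL_m(\F_2)$.
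\end{Fact}

\begin{Fact}[Tiep--Zalesskii \cite{TZ}]\label{tz}
For $n\geq5$, the least degree of a nontrivial representation of $\SL_n(\F_2)$ is $2^n-2$.
\end{Fact}

A group \emph{acts unipotently} on a module if all the composition factors are trivial. This property passes to subquotients, extensions and tensor products. When a representation $V$ is fixed, we often use the same symbol for an element of $\Gamma$ and its image in $\GL(V)$.

\begin{lemma}\label{orbit}
Let $m\geq2$ and let $\chi:\Z^m\to\C^\times$ be a nontrivial character. Its orbit under $\SL_m(\Z)$ has at least $2^m-1$ elements, and at least $3^m-1$ elements if $\chi^2\neq1$.
\end{lemma}

\begin{proof}
We may assume that the orbit is finite. For $i\neq j$, the numbers $\chi(e_i)\chi(e_j)^k$ with $k\in\Z$ then form a finite set. So $\chi$ is a surjection onto a cyclic group of finite order $q\geq2$. The group $\SL_m(\Z)$ is transitive on such surjections. There are at least $p^m-1$ of them if the prime $p$ divides $q$. There are at least $4^m-2^m\geq3^m-1$ of them if $4$ divides $q$.
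\end{proof}

\begin{lemma}\label{solv}
Let $|I|=n-2$ and let $b$ be a letter with $|b|\notin I$. In every representation of $\Gamma$, the image of $T_b(F_I)$ is virtually solvable.
\end{lemma}

\begin{proof}
Let $a$ be a letter whose index is the other element of $[n]\setminus I$. Map $F_I\times F_I$ to $\Gamma$ by $(g,h)\mapsto T_b(g)T_a(h)$. By (\ref{r2}), the element $T_b(a^{-1})$ conjugates $T_a(g)$ to $T_b(g)T_a(g)$ for all $g$. Now apply Fact \ref{fp}.
\end{proof}

\section{The Case of Two Generators}

\begin{Prop}\label{comm}
Let $V$ be a representation of $\Gamma$ of degree less than $2^n$. Let $a$ be a letter, and let $i,j$ be indices different from $|a|$. Then $T_a([x_i,x_j])$ is unipotent on $V$.
\end{Prop}

\begin{proof}
We may take $\{i,j\}=\{1,2\}$. Put $s=n-2\geq3$ and $G=F_{\{1,2\}}$. Let $E$ be the set of the $2s$ letters of $\{3,\dots,n\}$. The subgroups $T_a(G)$ with $a\in E$ commute, so the direct product $G^E$ acts on $V$. Each of its composition factors is an outer tensor product $U=\bigotimes_{a\in E}U_a$ of irreducible $G$-modules. Put
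$$L(U)=\{a\in E:\dim U_a\geq2\}.$$
It suffices to show that $L(U)$ is always empty. Suppose not. Let $D>0$ be the sum of the degrees of the factors with $L(U)\neq\emptyset$, counted with multiplicity.

\emph{Step 1: the diagonal copies of $G$.} For $A\subseteq E$, define the homomorphism $T_A(w)=\prod_{a\in A}T_a(w)$ on $G$. Call $A$ \emph{balanced} if it is closed under inversion. There are $2^s$ balanced sets.

If $A$ is not balanced, choose $a\in A$ with $a^{-1}\notin A$. For $b\in A\setminus\{a\}$, Lemma \ref{rel}(ii) shows that $T_b(a^{-1})$ conjugates $T_{A\setminus\{b\}}$ to $T_A$. By induction, $T_A$ is conjugate in $\Gamma$ to $T_a$. Let $\Pi$ be the group of signed permutations of $x_3,\dots,x_n$ of determinant $1$. It is transitive on $E$. So all the homomorphisms $T_A$ with $A$ not balanced are conjugate.

\emph{Step 2: some $L(U)$ is large.} Let $W$ be a $G^E$-module, and let $G$ act on it through the diagonal of the factors in $A$. Write $\ell_A(W)$ for the sum of the degrees of those $G$-composition factors that have degree at least $2$. By Step 1, $\ell_A(V)$ takes a single value $\lambda$ on the sets that are not balanced. Summing over the singletons gives
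\begin{equation}\label{single}
2s\lambda=\sum_U|L(U)|\dim U .
\end{equation}

Let $a\in L(U)$ and $a\notin A$. We claim that
\begin{equation}\label{flip}
\ell_A(U)+\ell_{A\cup\{a\}}(U)\geq\dim U .
\end{equation}
Indeed, let $W$ be the $G$-module $\bigotimes_{b\in A}U_b$. Let $\nu$ be the number of its composition factors of degree one, and put $k=\dim U/\dim W$. Then $\ell_A(U)=k(\dim W-\nu)$. Each factor of degree one, tensored with $U_a$, is irreducible of degree $\dim U_a\geq2$. Hence $\ell_{A\cup\{a\}}(U)\geq k\nu$, which proves the claim.

Summing (\ref{flip}) gives $\sum_A\ell_A(V)\geq4^sD/2$. Each balanced set contributes at most $D$ to this sum. Therefore $4^s\lambda+2^sD\geq4^sD/2$, and
$$2s\lambda\geq\big(s-2s\,2^{-s}\big)D>(s-1)D .$$
By (\ref{single}), some factor $U$ has $|L(U)|\geq s$.

\emph{Step 3: the degree.} Put $L=L(U)$. The group $\Pi$ permutes the composition factors. So $\dim V\geq2^{|L|}N$, where $N$ is the number of translates of $L$ under $\Pi$.
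\begin{itemize}
\item If $|L|\geq s+2$, we use $N\geq1$.
\item If $|L|=s+1$, then $L\neq E$, and $N\geq2$ by transitivity.
\item If $|L|=s$ and $L$ contains one letter of each index, the even sign changes give $N\geq2^{s-1}\geq4$.
\item If $|L|=s$ otherwise, consider the set of indices that occur twice in $L$ and the set of those that do not occur. They are disjoint and have the same size $k\geq1$. As $\Pi$ induces all permutations of the indices, $N\geq\binom sk\binom{s-k}k\geq6$.
\end{itemize}
In every case $\dim V\geq2^{s+2}=2^n$, a contradiction.
\end{proof}

\section{The Unitary Case}

\begin{proof}[\normalfont\textsc{Proof of Theorem A}]
Let $V$ be unitary of degree at most $2^n-2$. All the equalities below hold in $\GL(V)$. A unipotent unitary operator is the identity. So by Proposition \ref{comm}, the operator $T_a(w)$ depends only on the class of $w$ in the abelianization.

Fix an index $i$ and put $I=[n]\setminus\{i\}$. The operators $T_a(x_i)$, for $a$ a letter of $I$, commute with each other. By Lemma \ref{rel}(ii), conjugation by a transvection $T_b(c)\in\Gamma_I$ multiplies $T_c(x_i)$ by $T_b(x_i)^{-1}$, multiplies $T_{c^{-1}}(x_i)$ by $T_b(x_i)$, and fixes the others. Thus each $K_a(x_i)$ commutes with $\Gamma_I$. The signed permutations in $\Gamma_I$ permute these operators transitively. So $k_i=K_a(x_i)$ does not depend on $a$.

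For $j\neq i$ we may write $k_j=K_a(x_j)$ with $|a|\notin\{i,j\}$. This element comes from $\Gamma_I$, so it commutes with $k_i$. Hence $e_i\mapsto k_i$ defines a unitary representation $\kappa$ of $\Z^n$. We have $K_a(w)=\kappa(\bar w)$, where $\bar w$ is the class of $w$.

Given a transvection $\varphi=T_b(c)$ and an index $i$, choose $a$ with $|a|\notin\{i,|b|,|c|\}$. Then
$$\varphi k_i\varphi^{-1}=K_a(\varphi(x_i))=\kappa(\varphi(e_i)).$$
So the set of characters occurring in $\kappa$ is stable under $\SL_n(\Z)$. It has at most $2^n-2$ elements. By Lemma \ref{orbit}, $\kappa$ is trivial. By Fact \ref{magnus}, $V$ factors through $\SL_n(\Z)$.

Next, the characters of $T_{x_n}(F_{[n-1]})$ on $V$ form a set stable under $\SL_{n-1}(\Z)$. Since $3^{n-1}-1>2^n-2$, Lemma \ref{orbit} shows that their squares are trivial. Thus the square of every transvection acts trivially, and $V$ factors through $\SL_n(\F_2)$ by Fact \ref{bms}. The last assertion is Fact \ref{tz}.
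\end{proof}

\begin{proof}[\normalfont\textsc{Proof of Theorem B}]
Let $\Delta$ be a subgroup of index $k$, with $1<k\leq2^n-1$. The functions on $\Gamma/\Delta$ with sum zero form a nontrivial unitary representation of degree $k-1$. By Theorem A, we have $k=2^n-1$, and $\Delta$ is the preimage of a subgroup of $\SL_n(\F_2)$.

This subgroup has odd index. It therefore contains a Sylow $2$-subgroup, which is a Borel subgroup, and so it is parabolic. It stabilizes a subspace of some dimension $j$ with $0<j<n$. The number of such subspaces is $2^n-1$ for $j\in\{1,n-1\}$, and it is larger for the other values of $j$. Hence $j\in\{1,n-1\}$, and $\Delta$ is the whole stabilizer.
\end{proof}

\section{The Restriction to $n-2$ Generators}

In this section, $V$ is a representation of $\Gamma$ in which the transvections are unipotent. Its degree is arbitrary. For letters $a,b$ with distinct indices, put
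$$X_{ab}=\log T_a(b)\in\End(V).$$
Fix $I\subset[n]$ with $|I|=n-2$, and a letter $t$ with $|t|\notin I$. The group $\Gamma_I$ acts on $\End(V)$ by conjugation. We study two submodules, $\p$ and $M$.

Let $P$ be the Zariski closure of the image of $T_t(F_I)\,T_{t^{-1}}(F_I)$, and let $\p\subseteq\End(V)$ be its Lie algebra. By Lemma \ref{rel}(i), $\Gamma_I$ normalizes $P$.

\begin{lemma}\label{P}
The group $P$ is unipotent. The $\Gamma_I$-module $\p/[\p,\p]$ is a quotient of $H_I\oplus H_I$.
\end{lemma}

\begin{proof}
The group $T_t(F_I)$ is generated by unipotent operators, so its closure is connected. By Lemma \ref{solv} this closure is solvable. It is triangularizable by the Lie--Kolchin theorem, hence unipotent. The same holds for $t^{-1}$, and the two groups commute. So $P$ is unipotent.

The group $F_I\times F_I$ maps equivariantly to the vector group $P/[P,P]\simeq\p/[\p,\p]$, with Zariski dense image. This gives the second assertion.
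\end{proof}

Let $M$ be the smallest subspace of $\End(V)$ that contains $X_{at}$ for all letters $a$ of $I$ and is stable under conjugation by $P$ and by $\Gamma_I$.

\begin{lemma}\label{M}
The $\Gamma_I$-module $\overline M=M/[\p,M]$ has a submodule $S$ with trivial action such that $\overline M/S$ is a quotient of $H_I^*$.
\end{lemma}

\begin{proof}
Let $q_a$ be the class of $X_{at}$. The group $P$ acts trivially on $\overline M$ and is normalized by $\Gamma_I$. So the $q_a$ generate $\overline M$ as a $\Gamma_I$-module.

Let $b,c$ be letters of $I$ with distinct indices. The element $K_t(c^{-1})$ of $P$ sends $t$ to $ctc^{-1}$. It therefore conjugates $T_b(t)$ to $T_b(ctc^{-1})$. Hence $\log T_b(ctc^{-1})$ lies in $M$ and has class $q_b$.

Now take logarithms in Lemma \ref{rel}(ii), with $w=t$ and $\varphi=T_b(c)$. The factors on the right commute, so
$$\varphi q_c=q_c-q_b,\qquad\varphi q_{c^{-1}}=q_{c^{-1}}+q_b,\qquad\varphi q_a=q_a\quad(a\neq c^{\pm1}).$$
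Thus the $q_a$ span $\overline M$, and each $q_a+q_{a^{-1}}$ is fixed by $\Gamma_I$. Let $S$ be the span of these fixed vectors. Modulo $S$, the displayed formulas are those for the action of $\varphi$ on the dual basis of $H_I^*$.
\end{proof}

\begin{Prop}\label{local}
The group $\IA_I$ acts unipotently on $V$.
\end{Prop}

\begin{proof}
The quotients of the lower central series of $\p$ are quotients of tensor powers of $\p/[\p,\p]$. By Lemma \ref{P}, $\IA_I$ acts unipotently on $\p$.

Put $M_0=M$ and $M_{k+1}=[\p,M_k]$. Then $M_k=0$ for large $k$, and $M_k/M_{k+1}$ is a quotient of $\p^{\otimes k}\otimes\overline M$. By Lemma \ref{M}, $\IA_I$ acts unipotently on $M$. It therefore acts unipotently on the unital subalgebra $\mathcal A$ of $\End(V)$ generated by $\p$ and $M$.

Let $a,b$ be letters of $I$ with distinct indices. The algebra $\mathcal A$ contains $T_a(t)^{\pm1}$ and $T_t(b)^{\pm1}$. By Lemma \ref{rel}(i),
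$$T_t(b)\,T_a(t)\,T_t(b)^{-1}=T_a(t)\,T_a(b).$$
So $\mathcal A$ contains $T_a(b)$, and hence the whole image of $\C[\Gamma_I]$.

Let $W$ be a composition factor of $V$ under $\Gamma_I$. By Burnside's theorem, $\End(W)$ is a subquotient of $\mathcal A$. So $\IA_I$ acts unipotently on $\End(W)$. The Zariski closure of $\Gamma_I$ in $\GL(W)$ is reductive, and so is its image in $\GL(\End(W))$. This image has no nontrivial normal unipotent subgroup. Hence $\IA_I$ acts trivially on $\End(W)$, that is, by scalars on $W$.

Finally $K_a(b)$ is unipotent, being a product of two commuting transvections. Its scalar is thus $1$. By Fact \ref{magnus}, $\IA_I$ acts trivially on $W$.
\end{proof}

Let $U$ be the Zariski closure of the image of $\IA_I$, and let $\uu$ be its Lie algebra. By Proposition \ref{local}, $U$ is unipotent. As in Lemma \ref{P}, Fact \ref{magnus} shows that $\uu/[\uu,\uu]$ is a quotient of $H_I^*\otimes\Lambda^2H_I$.

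\begin{lemma}\label{levi}
There is an algebraic homomorphism $\sigma:\SL(H_I)\to\GL(V)$ with the following properties.

(i) The Zariski closure of the image of $\Gamma_I$ is $U\cdot\sigma(\SL(H_I))$.

(ii) Suppose that a $\Gamma_I$-subquotient of $\End(V)$ is pulled back from an algebraic representation of $\SL(H_I)$. Then conjugation by $\sigma$ induces that representation on it.
\end{lemma}

\begin{proof}
Let $\widehat G$ be the Zariski closure of the image of $\Gamma_I$ in $\GL(V)\times\SL(H_I)$. It contains $U\times1$ as a normal subgroup. The group $\SL_{n-2}(\Z)$ maps to $\widehat G/U$ with dense image, and its elementary matrices have unipotent images.

Apply Fact \ref{bms} to a faithful representation of $\widehat G/U$. We obtain a surjective algebraic homomorphism $\SL(H_I)\to\widehat G/U$. Its composite with the second projection is the identity on $\SL_{n-2}(\Z)$, hence everywhere. So the second projection identifies $\widehat G/U$ with $\SL(H_I)$.

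By the Levi decomposition, $\widehat G\to\SL(H_I)$ has an algebraic section. Let $\sigma$ be its first component. Then (i) is clear. For (ii), the group $\widehat G$ acts on the subquotient through each of its two projections. These algebraic actions agree on $\Gamma_I$, so they are equal.
\end{proof}

\section{Proof of the Main Theorem}

In this section, $V$ is a representation of $\Gamma$ of degree less than $2^m-1$, where $m=n-2$.

\subsection{The transvections}

\begin{Prop}\label{unip}
The transvections are unipotent on $V$.
\end{Prop}

\begin{proof}
Let $|I|=m$ and let $b$ be a letter with $|b|\notin I$. Let $F_I$ act on $V$ through $T_b$, and let $W$ be the direct sum of the composition factors. The Zariski closure of $F_I$ in $\GL(W)$ is reductive. By Lemma \ref{solv}, its identity component is a torus. So it contains no unipotent element other than $1$.

By Proposition \ref{comm}, the commutators $[x_i,x_j]$ with $i,j\in I$ therefore act trivially on $W$. Thus $W$ is a sum of characters of $\Z^m$. Since $\Gamma_I$ normalizes $T_b(F_I)$, the set of these characters is stable under $\SL_m(\Z)$. It has fewer than $2^m-1$ elements. By Lemma \ref{orbit}, all the characters are trivial.
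\end{proof}

All of Section 5 now applies to $V$. We put
$$Y=\log K_{x_1}(x_2)=X_{x_1x_2}+X_{x_1^{-1}x_2}.$$

\subsection{The gradings}

For a subset $I$ with $|I|=m$, let $\epsilon_I(a)$ be $1$ if $a$ is a letter of $I$, and $0$ otherwise. Let $\eta_I$ be $1$ if $\{1,2\}\subseteq I$, and $0$ otherwise.

\begin{Prop}\label{grading}
For each $I$ with $|I|=m$, there is a grading $V=V(1)\oplus\dots\oplus V(m-1)$ with the following property. Let $\mathcal E_I^k$ be the space of operators that map each $V(j)$ into $\bigoplus_{l\geq j+k}V(l)$. Then
\begin{align}
X_{ab}&\in\mathcal E_I^{\,\epsilon_I(b)-\epsilon_I(a)}\qquad\text{whenever }|a|\neq|b|,\label{degX}\\
Y&\in\mathcal E_I^{\,\epsilon_I(x_2)-\epsilon_I(x_1)+\eta_I}.\label{degY}
\end{align}
\end{Prop}

\begin{proof}
Take $\sigma$ as in Lemma \ref{levi}. Put $\omega=e^{2\pi i/m}$ and $z=\sigma(\omega\cdot\mathrm{id})$, so that $z^m=1$.

Suppose that $\omega\cdot\mathrm{id}$ acts by $\omega^r$ on an irreducible $\SL_m(\C)$-module, where $0\leq r<m$. The least dominant weight in this class modulo the root lattice is the highest weight of $\Lambda^r\C^m$. It is a weight of the module, and so are its conjugates under the Weyl group. The module thus has degree at least $\binom mr$. Now
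$$\sum_{r=0}^{m-1}\binom mr=2^m-1>\dim V .$$
So some $\omega^{r_0}$ is not an eigenvalue of $z$. For $1\leq j\leq m-1$, let $V(j)$ be the eigenspace of $z$ for $\omega^{r_0+j}$.

Say that an operator $Z$ has \emph{weight} $k$ if $zZz^{-1}=\omega^kZ$. Because the eigenvalue $\omega^{r_0}$ is missing, an operator of weight $k\in\{-1,0,1\}$ maps $V(j)$ into $V(j+k)$, where $V(0)=V(m)=0$. So it lies in $\mathcal E_I^k$. Note also that $\mathcal E_I^k\mathcal E_I^l\subseteq\mathcal E_I^{k+l}$.

Let $t$ be any letter with $|t|\notin I$, and form $\p$ and $M$ as in Section 5. Choose complements stable under $z$ for $[\uu,\uu]$ in $\uu$, for $[\p,\p]$ in $\p$, and for $[\p,M]$ in $M$.

The scalar matrix $\omega\cdot\mathrm{id}$ acts by $\omega$ on $H_I$ and on $H_I^*\otimes\Lambda^2H_I$. It acts by $\omega^{-1}$ on $H_I^*$. By Lemmas \ref{P}, \ref{M} and \ref{levi}(ii), the first two complements have weight $1$, and the third is spanned by operators of weights $0$ and $-1$.

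The first two complements generate the nilpotent Lie algebras $\uu$ and $\p$. The third generates $M$ under the nilpotent action of $\p$. Hence
$$\uu\subseteq\mathcal E_I^1,\qquad\p\subseteq\mathcal E_I^1,\qquad M\subseteq\mathcal E_I^{-1}.$$

We now check (\ref{degX}) in four cases.
\begin{itemize}
\item If $|a|\notin I$ and $|b|\in I$, take $t=a$. Then $X_{ab}\in\p\subseteq\mathcal E_I^1$.
\item If $|a|\in I$ and $|b|\notin I$, take $t=b$. Then $X_{ab}\in M\subseteq\mathcal E_I^{-1}$.
\item If both indices are in $I$, then $T_a(b)\in U\cdot\sigma(\SL(H_I))$. Both factors lie in the algebra $\mathcal E_I^0$, since the image of $\sigma$ commutes with $z$. So $X_{ab}\in\mathcal E_I^0$.
\item If neither index is in $I$, then $T_a(b)$ commutes with $\Gamma_I$. By Lemma \ref{levi}(i) it commutes with $z$, and $X_{ab}\in\mathcal E_I^0$.
\end{itemize}
When $\eta_I=0$, (\ref{degY}) follows from (\ref{degX}). When $\eta_I=1$, we have $Y\in\uu\subseteq\mathcal E_I^1$.
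\end{proof}

\subsection{The comparison of the restrictions}

It suffices to prove the Main Theorem when $V$ is irreducible. Consider a monomial
$$Z=Y\,X_{a_1b_1}\cdots X_{a_rb_r},\qquad r\geq0,$$
and put $a_0=x_1$, $b_0=x_2$. By Proposition \ref{grading}, for every $I$ with $|I|=m$ we have $Z\in\mathcal E_I^{\delta_I}$, where
$$\delta_I=\eta_I+\sum_{j=0}^r\big(\epsilon_I(b_j)-\epsilon_I(a_j)\big).$$
An operator in $\mathcal E_I^1$ is nilpotent. So if $\mathrm{tr}\,Z\neq0$, then $\delta_I\leq0$ for every $I$.

These inequalities cannot all hold. Indeed, $\sum_I\epsilon_I(a)=\binom{n-1}{m-1}$ does not depend on the letter $a$, and therefore
$$\sum_I\delta_I=\sum_I\eta_I=\binom{n-2}{m-2}>0 .$$
Thus $\mathrm{tr}\,Z=0$ for every monomial $Z$.

The transvections generate $\Gamma$ and are polynomials in the $X_{ab}$. By Burnside's theorem, the monomials in the $X_{ab}$ span $\End(V)$. The trace form is nondegenerate, so $Y=0$. By Fact \ref{magnus}, $\IA_n$ acts trivially on $V$. By Proposition \ref{unip} and Fact \ref{bms}, $V$ is algebraic.

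Finally, take an irreducible representation of $\Aut(F_n)$ or of $\Out(F_n)$ of degree less than $2^{n-2}-1$, and pull it back to $\Gamma$. The group $\IA_n$ acts unipotently, so it fixes a nonzero vector. It is normal in $\Aut(F_n)$, so its fixed space is a submodule, and hence the whole space. The Main Theorem is proven.\hfill$\square$

\section{A Representation of Degree $2^n-1$}

\begin{proof}[\normalfont\textsc{Proof of Theorem C}]
The lower bounds are the Main Theorem and Theorem A. For the upper bound we use the well-known crossed homomorphism given by the Fox calculus.

For $\varphi\in\Gamma$, let $J(\varphi)$ be the matrix of Fox derivatives $\partial\varphi(x_i)/\partial x_j$, with entries taken in the group ring of $\Z^n$. The chain rule reads $J(\varphi\psi)=\varphi(J(\psi))J(\varphi)$. So $\det J(\varphi)$ is a unit. It therefore equals, up to sign, an element $h(\varphi)$ of $\Z^n$. In additive notation,
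$$h(\varphi\psi)=h(\varphi)+\varphi\,h(\psi).$$
Thus $\Gamma$ acts on the set $\F_2^n$ by $v\mapsto\varphi(v)+h(\varphi)$.

The element $K_{x_i}(x_j)$ sends $x_i$ to $x_j^{-1}x_ix_j$, so its Jacobian has determinant $x_j^{-1}$. It acts as the translation by $e_j$. Hence $\IA_n$ acts as the full group of translations.

Consider the functions on $\F_2^n$ with sum zero. They form a unitary representation of degree $2^n-1$. Each nontrivial character of the translation group occurs in it once, and $\Gamma$ permutes these characters transitively. The representation is therefore irreducible, and $\IA_n$ acts nontrivially on it.
\end{proof}

\end{document}
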